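\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{principle}[thm]{Principle}
\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}

\renewcommand{\c}{{\mathbb C}}
\renewcommand{\o}{{\mathcal O}}
\renewcommand{\a}{{\mathbb A}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\gm}{{\mathbb G}_m}
\newcommand{\ga}{{\mathbb G}_a}
\newcommand{\bir}{\operatorname{Bir}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\tot}{\operatorname{Tot}}
\newcommand{\rad}{\operatorname{Rad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
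\newcommand{\Sp}{\mathrm{Sp}}

\begin{document}

\title{Algebraic subgroups of the Cremona group of rank 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the maximal connected algebraic subgroups of $\operatorname{Bir}(X)$ for every rationally connected complex 4-fold $X$, in particular for $X={\mathbb P}^4$.

We also show that a connected algebraic subgroup lying in no maximal one acts on a vector bundle of rank at most 2, over a base taken from a short list.
\end{abstract}

\maketitle

We work over $\c$, and call a subgroup of $\bir(X)$ {\it maximal} if it is maximal among the connected algebraic subgroups.

The maximal subgroups of $\bir(\p^2)$ go back to Enriques \cite{Enr}. Those of $\bir(\p^3)$ were listed by Enriques and Fano and established by Umemura \cite{Ume}; a proof by the minimal model program is in \cite{BFT}. For $\bir(\p^4)$ there are partial results. Demazure treats the groups that contain a torus of maximal rank \cite{Dem}, Blanc and Floris make a first reduction for Fano fibrations over $\p^1$ \cite{BF}, and Floris and Zikas find maximal subgroups acting on quadric fibrations \cite{FlZ}. In the other direction, following \cite{FoZ, FFZ}, Koll\'ar constructs connected algebraic subgroups of $\bir(\p^4)$ that lie in no maximal one \cite{Kol}.

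Here we give the classification in dimension 4. We start from the observation in \cite{Kol} that an invariant divisor which moves allows the unipotent radical to grow. We turn it into a statement about regular functions on the dense orbit, and then classify the orbits.

The list uses two constructions. First, let $X$ be smooth and quasi-projective, with a very ample $L$ such that $h^0(X,L)<\infty$. Embed $X$ by the complete linear system $|L|$, and let $G_X$ be the identity component of the group of projective automorphisms of its closure.

Second, let $\Omega=G/H$ and $N_\Omega:=N_G(H)/H$. The $G$-varieties with general orbit $\Omega$ and quotient $\p^1$ are birationally classified by Galois covers $C\to\p^1$ with group $\Delta\subset\pi_0(N_\Omega)$; see (\ref{forms.say}). We denote them by $\Omega_C$. If $\Delta$ lifts to $N_\Omega$, then $\Omega_C=(\Omega\times C)/\Delta$.

We write $\tot E$ for the total space of a vector bundle, $L^\times$ for a line bundle minus its zero section, and $TU\subset\SL_2$ for the standard Borel subgroup. A flag variety is any $G/P$ with $P$ parabolic.

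\begin{thm}\label{main.thm}
Let $X$ be a rationally connected 4-fold. A nontrivial connected algebraic subgroup $G\subset\bir(X)$ is maximal iff $(X,G)$ is birationally equivalent to one of the following.

In the first five cases $X$ is homogeneous and $G=G_X$.
\begin{enumerate}
\item $X$ is the fiber product, over a flag variety, of any number of total spaces of nontrivial nef line bundles, and of at most one $L^\times$, where neither $L$ nor $L^{-1}$ is nef.
\item $X$ is the smooth locus of $\sym^2\p^2$.
\item $X$ is the complement of $(x_0=x_1=0)$ in
$$\bigl(x_0w_1-x_1w_0=f(y,z)\bigr)\subset\p(1,1,a,b,d-1,d-1).$$
Here $y,z$ have degrees $a,b\geq1$, and $f\neq0$ is weighted homogeneous of degree $d\geq 2$, without linear terms.
\item $X=(x_0w_1-x_1w_0=y^m)\subset\tot\bigl(\o(a,a')\oplus\o(ma-1,ma')^{\oplus2}\bigr)$ over $\p^1_x\times\p^1$, where $m\geq2$, $a\geq1$ and $a'\geq0$.
\item $X=\SL_2\times^{TU}\a^3$, where $T$ gives the coordinates $y,z,w$ the degrees $a$, $b=ma-2$, $c=ia+jb-2$, and $U$ acts through the derivation
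$$y^m\partial_z+y^iz^j\partial_w,\qquad 0\leq i<m,\quad 1\leq j<a,\quad (m,j)\neq(1,1).$$
\end{enumerate}
In the other cases $G$ is semisimple.
\begin{enumerate}\setcounter{enumi}{5}
\item $\PGL_2\times\PGL_2$ acts on $\p^1\times(\PGL_2/\Gamma)$, where $\Gamma$ is $S_4$, $A_5$, or dihedral of order $\geq8$.
\item $X=\Omega_C$, where $C$ has genus $\geq1$ and $\Omega$ is $\SO_4/\SO_3$, $\p^1\times(\SO_3/\SO_2)$ or $\SL_2/\Gamma$. Here $\Gamma$ is cyclic of order $\geq3$, binary dihedral or binary tetrahedral. We have $\pi_0(N_\Omega)=\z/2$, except that it is $S_3$ for the quaternion group.
\item $\SO_3$ acts on $\bigl(x_1^2+x_2^2+x_3^2=g(s,t)\bigr)\subset\a^5$. The double plane $\bigl(u^2=g(s,t)\bigr)$ is irreducible, and either it is not ruled, or $u\mapsto-u$ is a Geiser or Bertini involution.
\item $\PGL_2$ acts on $\p^1\times B$, where $B$ is a nonrational, rationally connected 3-fold.
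\end{enumerate}
The varieties in {\rm(1--8)} are rational.
\end{thm}

So the maximal subgroups of $\bir(\p^4)$ are (\ref{main.thm}.1--8), together with (\ref{main.thm}.9) for those $B$ such that $\p^1\times B$ is rational. Whether such a $B$ exists is a rationality question that we do not address.

The $\SO_4$ case of (\ref{main.thm}.7) is due to \cite{FlZ}, and the toric members of (\ref{main.thm}.1) belong to the theory of \cite{Dem}. The entries overlap for some small parameters; for instance the quadric $Q^4$ appears in (\ref{main.thm}.1) and (\ref{main.thm}.3). We do not tabulate these coincidences, but the next theorem gives a criterion for them.

Call a homogeneous space $X$ of a connected linear group {\it epimorphic} if $\o(X)=\c$. This means that the stabilizer is epimorphic in the sense of Bien and Borel \cite{BB}. Spaces of sections on such varieties, and their embeddings with small boundary, are studied in \cite{BB, BBK}.

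\begin{thm}\label{gen.thm}
Let $G\subset\bir(X)$ be a connected linear algebraic subgroup, with $\dim X$ arbitrary.
\begin{enumerate}
\item If $G$ is maximal and not reductive, then it has an epimorphic dense orbit.
\item If $X$ is homogeneous under $G$, and $h^0(X,L)<\infty$ for some very ample $L$, then $G_X$ is the unique maximal subgroup containing $G$.
\item Two such groups $G_X, G_{X'}$ are conjugate iff $X$ and $X'$ are isomorphic in codimension 1.
\end{enumerate}
\end{thm}

In Umemura's list, only groups without a dense orbit vary in continuous families. This changes in dimension 4.

\begin{exmp}
Take $a=b=2$ in (\ref{main.thm}.3), and let $f$ be a binary form of degree $\geq4$. The graded ring $\oplus_eH^0(X,\o(e))$ depends only on the conjugacy class of $G_X$. Its quotient by the elements of degree 1 is $\c[y,z,w_0,w_1]/(f)$, which determines $f$ up to $\GL_2$. Thus $\bir(\p^4)$ has uncountably many conjugacy classes of maximal subgroups with a dense orbit.
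\end{exmp}

Our last theorem locates the subgroups that Theorem~\ref{main.thm} does not reach.

\begin{thm}\label{non.thm}
Let $X$ be a rationally connected 4-fold, and $G\subset\bir(X)$ a connected algebraic subgroup that lies in no maximal one. Then $G$ is conjugate to a group of fiberwise affine automorphisms of a vector bundle $E$ over an affine variety $W$, and one of the following holds.
\begin{enumerate}
\item $E$ is a line bundle, $W$ is a nonrational 3-fold, and $G$ acts trivially on $W$.
\item $E$ is a line bundle, and $G$ acts on $W$ through $\PGL_2=\SO_3$. Either $W=\PGL_2/\Gamma$ with $\Gamma$ as in {\rm(\ref{main.thm}.6)}, or $W$ is open in $\bigl(x_1^2+x_2^2+x_3^2=g(t)\bigr)$, where $\bigl(u^2=g(t)\bigr)$ has genus $\geq1$.
\item $E$ has rank 2, $W\subset\p^2$ is the complement of a smooth conic, and $G$ acts on $W$ through $\SO_3$.
\end{enumerate}
\end{thm}

The 4-dimensional examples of \cite{FFZ, Kol} are of the first two kinds. We do not claim that every group as in (\ref{non.thm}.1--3) fails to lie in a maximal one.

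\section{Groups with a unipotent radical}

The proof of Theorem~\ref{gen.thm} rests on the following.

\begin{principle}
A normal vector subgroup can be multiplied by any regular function on its orbit space, so a maximal group leaves no such functions. Conversely, if there are no functions on the dense orbit, then a larger group cannot add a divisor to it.
\end{principle}

\begin{say}[Conventions]\label{conv.say}
Birational actions are regularized by \cite{Wei}. To {\it shrink} a $G$-variety is to replace it by a dense, $G$-stable open subset. After shrinking, quotients by normal subgroups exist; see \cite{PV}. On a rationally connected variety, all connected algebraic groups of birational maps are linear.

We replace a connected linear group by a finite cover whenever convenient. Then every line bundle on a smooth $G$-variety has a linearization, unique up to a character \cite{KKLV}. So if $G_X$ is defined, it contains every connected linear group acting regularly and faithfully on $X$.

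Let $J\subset G$ be a normal vector subgroup. After shrinking, $X\to W:=X/J$ is an equivariant torsor under a $G$-bundle $E$, the quotient of $J\otimes\o_W$ by the stabilizers. Whenever $X\to W$ is an equivariant torsor under a vector bundle $E$, each finite dimensional submodule of $H^0(W,E)$ acts by translations, and generates with $G$ a connected algebraic group.

We use the results of Enriques and Umemura \cite{Enr, Ume, BFT} in the following form. For $n\leq3$, every connected algebraic subgroup of $\bir(\p^n)$ lies in a maximal one. The maximal ones are the actions of $\PGL_2$ on the 3-folds $W$ in (\ref{non.thm}.2), and certain groups with an epimorphic dense orbit.

A nonrational, rationally connected 3-fold is not ruled, so no nontrivial connected algebraic group acts on it.
\end{say}

\begin{lem}\label{step.lem}
Let $X$ be homogeneous under $G$, and $J\subset G$ a normal vector subgroup that is a simple $G$-module. Assume that $W=X/J$ is epimorphic. Then either $X$ is epimorphic, or $X\cong W\times\a^r$ with $r>0$, where $G$ acts diagonally, by affine maps on $\a^r$.
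\end{lem}

Proof. Assume that $\o(X)\neq\c$. The $J$-invariants in $\o(X)/\c$ form a nonzero $G$-module. Choose a simple submodule $K/\c$. The functions in $K$ give an equivariant map from $X$ to an affine space $\a^r$, on which $J$ acts by translations. The resulting $G$-map $J\to(K/\c)^*$ is nonzero since $\o(X)^J=\c$, hence it is an isomorphism. So $J$ is simply transitive on $\a^r$, and $X\to W\times\a^r$ is an isomorphism. \qed

\begin{say}[Proof of Theorem~\ref{gen.thm}]
For (1), choose $J$ as in (\ref{step.lem}) in the center of the unipotent radical. Let $X\to W$ and $E$ be as in (\ref{conv.say}). By maximality $H^0(W,E)\subset G$, so this is a finite dimensional, nonzero, torsion free $\o(W)$-module. Thus $\o(W)=\c$, and this stays true after any shrinking. So there are no nonconstant invariant rational functions, and we may assume that $X$ is homogeneous. The second alternative of (\ref{step.lem}) is impossible, since there $G$ could be enlarged by $\PGL_{r+1}$.

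For (2), note that $\o(X)=\c$, since it acts faithfully on $H^0(X,L)$. Let $G\subset G'$ be connected and algebraic. Then $X$ is open in the dense orbit $X'$ of $G'$. If $X'\setminus X$ contains a prime divisor $D$, choose $g\in G'$ with $gD\neq D$. Then $gD-D$ is the divisor of a nonconstant function that is regular on $X$, a contradiction. So $X'\setminus X$ has codimension $\geq2$, and $L$ extends to $X'$ with the same sections. Therefore $G'\subset G_X$.

In particular, $X$ is isomorphic in codimension 1 to the dense orbit of $G_X$. This gives one direction of (3). Conversely, if $X$ and $X'$ are isomorphic in codimension 1, the last argument shows that $G_X\subset G_{X'}$, hence they are equal. \qed
\end{say}

\begin{lem}\label{prod.lem}
If $G\subset\bir(B)$ is maximal, then so is $\PGL_2\times G\subset\bir(\p^1\times B)$.
\end{lem}

Proof. Let $G'$ be a connected algebraic group containing it. After shrinking $B$, the Lie algebra of $G'$ is contained in
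$$H^0(\p^1\times B,T_{\p^1\times B})=\bigl(\mathfrak{sl}_2\otimes\o(B)\bigr)\oplus H^0(B,T_B).$$
So $G'$ preserves the projection to $B$, and acts on $B$ through $G$. The Lie algebra of the kernel is an $\mathfrak{sl}_2$-submodule, so it equals $\mathfrak{sl}_2\otimes K$. Here $K\subset\o(B)$ is a finite dimensional subring, thus $K=\c$. \qed

\section{Epimorphic 4-folds}

\begin{prop}\label{epi.prop}
\begin{enumerate}
\item The varieties {\rm(\ref{main.thm}.1--5)} are homogeneous under connected linear groups, and every line bundle on them has $h^0<\infty$.
\item Every epimorphic 4-fold is isomorphic in codimension 1 to one of them.
\end{enumerate}
\end{prop}

\begin{say}[Equivariant torsors]\label{tors.say}
For a semisimple group $S$, the equivariant torsors under an $S$-bundle $E$ on $W$ are classified by $H^1(W,E)^S$.

Let $L$ be a line bundle on $Y=S/P$. By Bott's theorem \cite{Bot}, $H^1(Y,L)^S\neq0$ only if $L$ is the relative canonical bundle of an equivariant $\p^1$-bundle $Y\to Y'$. Then this space is 1-dimensional, and the nontrivial torsor is $Y\times_{Y'}Y$ minus the diagonal. For $Y=\p^1$ it is the affine surface $\SL_2/T$.

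Let $W$ map to $\p^1_x$, and let $f$ be a section of a line bundle $L$ on $W$. By the Euler sequence, the equation
$$x_0w_1-x_1w_0=f \quad\mbox{in}\quad \tot\bigl(L(-1)^{\oplus 2}\bigr)$$
defines a torsor under $L(-2)$. Its class is $f$ times the generator of $H^1(\p^1,\o(-2))$.

If $\tot E$ is homogeneous, then $E$ is globally generated, since it is the normal bundle of the zero section.
\end{say}

\begin{say}[Bundles over $\p^1$]\label{p1.say}
A $TU$-module is a graded vector space $K$ with a locally nilpotent endomorphism $\delta$ of degree 2. We normalize so that a 1-dimensional module of degree $d$ induces $\o_{\p^1}(-d)$.

Let $V_n$ be the simple $\SL_2$-module of dimension $n+1$. By Frobenius reciprocity, the equivariant maps from $V_n$ to the sections of the sheaf induced by $K$ correspond to
$$\{v\in K_{-n}:\delta^{n+1}v=0\}.\eqno{(\ref{p1.say}.1)}$$
The values of these sections at the base point span the $\delta^kv$.

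For $\pi:X=\SL_2\times^{TU}F\to\p^1$ with $F$ affine, $\pi_*\o_X$ is induced by $\c[F]$. The vertical vector fields are induced by the derivations of $\c[F]$, with the operator $\ad\delta$.

Suppose that $F=\a^3$, that $\delta=y^m\partial_z+f(y,z)\partial_w$ with $m\geq1$, and that $\xi=\partial_y+p(y)\partial_z+q(y,z)\partial_w$. Then
$$[\delta,\xi]=-my^{m-1}\partial_z+(y^mq_z-f_y-pf_z)\partial_w.$$
Bracketing again, we get for every $a\geq1$ that
$$(\ad\delta)^{a+1}\xi=y^{ma-1}\,\partial_z^a\bigl(mf-yf_y-ypf_z+y^{m+1}q_z\bigr)\cdot\partial_w.\eqno{(\ref{p1.say}.2)}$$
\end{say}

\begin{say}[Proof of (\ref{epi.prop}.1)]
Once $h^0<\infty$ is known, the connected linear groups acting on $X$ generate an algebraic subgroup of $G_X$. So it is then enough to find a transitive set of such groups.

The case (\ref{main.thm}.2) is clear. In the other cases $X$ is affine over a flag variety $Y$, and its line bundles are pulled back from $Y$.

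For (\ref{main.thm}.1), let $M_i$ be the nef bundles. Choose a linear form on $\pic Y$ that is positive on the nonzero nef classes and, if $L$ is present, vanishes on $L$. It shows that, for any $L'$, only finitely many of the bundles $L'\otimes L^n\otimes\bigotimes M_i^{-n_i}$ with $n\in\z$ and $n_i\geq0$ have sections. Homogeneity follows by using scalings and translations in the fibers.

For (\ref{main.thm}.3--4), the sections form the graded coordinate ring of the affine hypersurface given by the same equation, since only a subset of codimension $\geq2$ is removed. All variables have nonzero nef degrees, so the graded pieces are finite dimensional. Translating $y$ or $z$ by a section from $Y$ changes the right hand side by an element of the ideal $(x_0,x_1)$, so these translations lift to $X$. We also have the translations $w_i\mapsto w_i+x_is$, where $s$ is a section of a nef bundle on $Y$. So $X$ is homogeneous.

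For (\ref{main.thm}.5), the inequalities give $a\geq2$, $b\geq1$ and $c\geq0$. Set $u:=(j+1)y^{m-i}w-z^{j+1}$. After inverting $y$, the kernel of $\delta$ is $\c[y^{\pm1},u]$. Since $u$ is nonconstant modulo $y$, we get $\ker\delta=\c[y,u]$. Both $y$ and $u$ have positive degree, so $\ker\delta^{n+1}$ is finite dimensional in each degree. By (\ref{p1.say}.1), the multiplicity of $V_n$ in $H^0(X,\o(e))$ is the dimension of $\ker\delta^{n+1}$ in degree $e-n$. This is finite, and zero for $n>e$.

Next, $\partial_y$ satisfies (\ref{p1.say}.1) by (\ref{p1.say}.2), since $j<a$. So does $\partial_w$, since $c\geq0$. If $m\geq2$ then $j\leq b$, and so does $\partial_z$. If $m=1$ then $[\delta,\partial_y]=-\partial_z$. Thus we get global vertical vector fields that span the tangent space of $F$ everywhere. They are triangular on every fiber, hence integrate to $\ga$-actions. \qed
\end{say}

\begin{say}[Proof of (\ref{epi.prop}.2)]\label{epi.pf}
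Let $X=G/H$ be epimorphic. Choose $P$ minimal among the parabolic subgroups containing $H$, and set $Y:=G/P$.

{\it Step 1: the semisimple part of $P$.}
A nonreductive subgroup of a semisimple group lies in a proper parabolic subgroup \cite{BT}. So the image of $H$ in $P/\rad P$ is reductive, and $A:=P/(H\rad P)$ is affine.

Suppose that $A$ is not a point. Then $\dim A\geq2$ and $\dim Y\leq2$. The simple factors of $P/\rad P$ are the simple factors of $G/\rad G$ that act trivially on $Y$, and one more if $Y=\p^2$. If only the former act on $A$, then $X$ maps onto $G\times^PA=Y\times A$, contradicting $\o(X)=\c$. So $Y=\p^2$ and $\dim A=2$. Minimality of $P$ gives $A=\SO_3/\OO_2$. Then $X=G\times^PA$ parametrizes unordered pairs of distinct lines in $\p^2$, which is (\ref{main.thm}.2).

{\it Step 2: a tower.}
From now on $P=H\rad P$. Let $S$ be the product of those simple factors of a Levi subgroup of $G$ that act nontrivially on $Y$. Then $S\rad G$ is still transitive, so we may assume that $G=S\rad G$.

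Let $P_u$ be the unipotent radical of $P$. Then $X_0:=G/HP_u\to Y$ is a torsor under a torus. Since $\o(X_0)=\c$, its character lattice $\Lambda$ embeds in $\pic Y$ and contains no nonzero nef class. So $\Lambda=0$ unless $Y$ has Picard number $\geq2$. Also $Y$ is not a point, since $X$ is not affine.

Take a series $P_u=N_0\supset N_1\supset\cdots$ of normal subgroups of $P$, whose quotients are simple $P$-modules. They are also simple under $HP_u$. So each $G/HN_{k+1}\to G/HN_k$ is either an isomorphism, or a torsor under the pullback of an irreducible homogeneous bundle on $Y$. Omitting the isomorphisms, we get a tower of epimorphic varieties
$$X\to\cdots\to X_1\to X_0\to Y.$$
The unipotent radical of $G$ acts on each step with trivial linear part. If $\dim Y=4$ then $X=Y$. We go through the other cases.

{\it Step 3: $\dim Y=3$.}
If $X=X_0$, or if $X$ is a line bundle, we get (\ref{main.thm}.1). Otherwise $X$ is one of the nontrivial torsors of (\ref{tors.say}). If $Y=\p^1\times Y'$ then $X=(\SL_2/T)\times Y'$, which is not epimorphic. If $Y$ is the variety of flags in $\p^2$, then $X$ is $\p^2\times\p^2$ minus the diagonal.

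{\it Step 4: $Y=\p^2$.}
If there are two steps of rank 1, both torsors are trivial, and $X=\tot(\o(a)\oplus\o(b))$ with $a,b\geq1$. Otherwise there is one step, under a twist $E$ of the tangent bundle. The only nontrivial torsor is the affine variety $\SL_3/\GL_2$, so $X=\tot E$. Removing the zero section gives an $L^\times$ over the variety of flags in $\p^2$, without nonconstant functions. This is (\ref{main.thm}.1).

{\it Step 5: $Y=\p^1\times\p^1$.}
Assume first that $\Lambda\neq0$, so $X_0=L^\times$. If the torsor $X\to X_0$ is trivial, then it is a nontrivial, globally generated line bundle. It is thus pulled back from a nef bundle on $Y$, and we get (\ref{main.thm}.1).

Otherwise the stabilizer in $S$ of a point of $X_0$ has no fixed point on the fiber, so $U\times U$ acts on the fiber by nontrivial translations. Thus $S$ is transitive on $X$, and its stabilizer has a 1-dimensional unipotent radical $U'\subset U\times U$. If $U'$ is a factor, the stabilizer is conjugate into $TU\times T$ or $T\times TU$. If not, it is conjugate into the normalizer of a diagonal $\SL_2$. In both cases $X$ maps onto an affine variety of positive dimension, a contradiction.

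Now let $\Lambda=0$. By (\ref{tors.say}), $X_1=\tot\alpha$ for a nontrivial nef $\alpha=\o(a,a')$, with fiber coordinate $y$. The class of $X\to X_1$, a torsor under some $\beta$, lies in
$$\textstyle\bigoplus_{m\geq0}\,y^m\cdot H^1(Y,\beta\otimes\alpha^{-m})^S.$$
A summand is nonzero only if $\beta\otimes\alpha^{-m}$ is $\o(-2,0)$ or $\o(0,-2)$. As $\alpha$ is nef and nontrivial, this happens at most once. So either $X=\tot(\alpha\oplus\beta)$ or, up to symmetry, $X=(x_0w_1-x_1w_0=y^m)$.

For $m=0$ the latter is not epimorphic. For $m=1$ we eliminate $y$, and get a sum of two line bundles. For $m\geq2$, the section $(y=w_0=w_1=0)$ has normal bundle $\alpha\oplus\beta$. So $\beta$ is nef, which forces $a\geq1$. This is (\ref{main.thm}.4).

{\it Step 6: $Y=\p^1$.}
Here $X=\SL_2\times^{TU}\a^3$. The tower gives homogeneous coordinates $y,z,w$, of degrees $a,b,c$, such that $\delta y\in\c$, $\delta z\in\c[y]$ and $\delta w=f(y,z)$. Since $X$ does not map to $\SL_2/T$, we have $\delta y=0$, and $\delta z$ is not a nonzero constant. Also $a\geq1$.

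Assume that $\delta z=0$. Then $b\geq1$. If $f=0$ then $c\geq1$, and we get (\ref{main.thm}.1). Otherwise $X=(x_0w_1-x_1w_0=f)$ by (\ref{tors.say}). The degree $d$ of $f$ is at least 2, or else the $w_i$ would give nonconstant functions. If $f$ has a linear term, we eliminate $y$ or $z$ and get (\ref{main.thm}.1). If not, we get (\ref{main.thm}.3).

We are left with $\delta z=y^m$, where $m\geq1$ and $b=ma-2$. Replacing $w$ by $w+q(y,z)$ changes $f$ by $y^mq_z$, so we may assume that $\deg_yf<m$. If $f=0$ then $\delta$ kills $w$. If $f=\lambda y^i\neq0$ then it kills $z-\lambda^{-1}y^{m-i}w$. Both reduce to the previous case. So let $y^iz^j$ be the monomial of $f$ with the largest $j$, where $j\geq1$.

The unipotent radical of $G$ acts nontrivially on $X_1=\tot\o(a)$, since a Levi subgroup preserves the zero section. So its Lie algebra contains a copy of $V_a$ that maps onto $H^0(\p^1,\o(a))$. By (\ref{p1.say}.1) there is a $\xi=\partial_y+p(y)\partial_z+q(y,z)\partial_w$ with $(\ad\delta)^{a+1}\xi=0$. In the bracket of (\ref{p1.say}.2), the coefficient of $y^iz^j$ is $m-i$ times its coefficient in $f$. Thus $j<a$.

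If $y^{i'}z^{j'}$ is another monomial of $f$, then $(i'-i)a=(j-j')(ma-2)$. So $a$ divides $2(j-j')$, which gives $j-j'=a/2$ and $i'-i=ma/2-1$. Since $i'<m$, we get $a=2$, and $f$ is a multiple of $z+\lambda y^{m-1}$. We take this as the new $z$. So in all cases we may assume that $f=y^iz^j$.

If $(m,j)=(1,1)$, then $\delta$ is linear and $X=\tot\o(a-2)^{\oplus3}$. Otherwise we have (\ref{main.thm}.5). \qed
\end{say}

\section{Lemmas on reductive groups}

\begin{lem}\label{hom.lem}
Let a semisimple group $S$ act transitively, with finite kernel, on a variety $\Omega$ of dimension $\leq4$. Then one of the following holds.
\begin{enumerate}
\item $\Omega=Y\times A$ with a product action, where $Y$ is a flag variety and $A$ is affine. If $A$ is not a point, it is $\SL_2/\Gamma$ with $\Gamma$ finite, $\SO_{n+1}/\SO_n$ or $\SO_{n+1}/\OO_n$ with $2\leq n\leq4$, $\SL_3/\GL_2$, or a quotient of $(\SL_2/T)^2$ by a subgroup of $(\z/2)^2$.
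\item $\Omega=L^\times$ for a nontrivial line bundle on a flag variety.
\item $\dim\Omega=4$, and either $\Omega$ is {\rm(\ref{main.thm}.2)}, or the image of $S$ in $\bir(\Omega)$ is not maximal.
\end{enumerate}
\end{lem}

Proof. Write $\Omega=S/H$ with $S$ simply connected. If $H$ is reductive, it acts orthogonally on the tangent space with finite kernel, so $\dim S\leq10$. Thus $S$ is $\SL_2$, $\SL_2^2$, $\SL_2^3$, $\SL_3$ or $\Sp_4$. Their reductive subgroups of codimension $\leq4$ that contain no simple factor give the list in (1).

Let $S$ be simple and $H$ nonreductive. Then $H$ lies in a maximal parabolic subgroup $P$. The case $S=\SL_2$ is clear. Otherwise $S/P$ is $\p^2,\p^3,Q^3,\p^4$ or $Q^4$, and $[P,P]$ is perfect. So if $\dim P/H\leq1$, then $P/H$ is a point, $\p^1$ or $\gm$, and we get (1) or (2).

There remains $S=\SL_3$ with $\dim H=4$. As $H$ is not reductive, $H\cap P_u$ is nontrivial. If it is a line, then $H$ has codimension 1 in a Borel subgroup, and contains the unipotent radical of the other maximal parabolic subgroup. So we may assume that $P_u\subset H$. The 2-dimensional group $H/P_u\subset\GL_2$ either has a unipotent radical, giving (2), or is a maximal torus or its normalizer. Then $\Omega$ is $\p^2\times\p^2$ minus the diagonal, or (\ref{main.thm}.2).

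Note that in all these cases with $S$ simple, $N_\Omega^\circ$ is trivial or $\gm$, unless $\Omega$ is $\SL_2$ or $\PGL_2$.

Finally, let $S=S_1\times S_2$ with $S_1$ simple and $S_2\neq 1$, and let $\Omega_1$ be an $S_1$-orbit. Then $\Omega=S_2\times^{H_2}\Omega_1$, where $S_2/H_2=\Omega/S_1$, and $H_2$ acts through a homomorphism to $N_{\Omega_1}$. If $\Omega_1$ is projective then $N_{\Omega_1}=1$, so $\Omega_1$ splits off and we use induction. So assume that no simple factor has projective orbits.

Suppose that all simple factors have 2-dimensional orbits. If these are all affine, then $H^\circ$ is a torus and we are in case (1). Otherwise we may assume that $\Omega_1=\o(a)^\times$. Then $N_{\Omega_1}=\gm$ acts on $\Omega$, commuting with $S$. This gives (2) if $\dim\Omega=3$, and (3) if $\dim\Omega=4$.

So we may assume that $\dim\Omega_1\geq3$. Then $\Omega/S_1$ is a point or $\p^1$. The simple factors of $S_2$ that act trivially on it map to $N_{\Omega_1}$ with finite kernel. If there is one, it maps onto $N_{\Omega_1}$, and any further factor would have projective orbits. So $\Omega=\Omega_1$ is affine.

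If there is none, then $S_2=\SL_2$, and $H_2=TU$ has nontrivial image in $N_{\Omega_1}$. If the image is a torus, it acts on $\Omega$ and commutes with $S$. Otherwise $\Omega_1$ is $\SL_2$ or $\PGL_2$, and $TU\to N_{\Omega_1}$ extends to $\SL_2$. Then $\Omega=\p^1\times\Omega_1$ is an open orbit in $\p^1\times Q^3$ or $\p^1\times\p^3$. Both cases give (3). \qed

\begin{say}[Twisted forms]\label{forms.say}
Let a semisimple group $G$ act on $X$ with orbits of dimension $\leq3$ and rational quotient $B$. By (\ref{hom.lem}), only countably many conjugacy classes of stabilizers occur. So, after shrinking, all orbits are isomorphic to one $\Omega=G/H$. Then the fixed locus $X^H\to B$ is an $N_\Omega$-torsor, and $X=\Omega\times^{N_\Omega}X^H$; see \cite[2.8]{PV}.

If this torsor is generically trivial, we say that $X$ is {\it untwisted}. Then $X=\Omega\times B$ after shrinking. This always holds for flag varieties and for the $L^\times$, where $N_\Omega$ is $1$ and $\gm$. By (\ref{hom.lem}), a twisted $X$ has $\Omega$ equal to
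$$\SO_3/\SO_2,\quad \p^1\times(\SO_3/\SO_2),\quad \SO_4/\SO_3\quad\mbox{or}\quad \SL_2/\Gamma.\eqno{(\ref{forms.say}.1)}$$

Let $C$ be a component of $X^H/N_\Omega^\circ$. It is a Galois cover of $B$, and describes the monodromy on the components of $\Omega^H$. If $N_\Omega$ is finite, then $C\to B$, with the embedding of its Galois group in $N_\Omega$, determines $X$. The same holds with $\pi_0(N_\Omega)$ if $B=\p^1$, and every such cover occurs. Indeed
$$H^1\bigl(\c(t),N_\Omega\bigr)\to H^1\bigl(\c(t),\pi_0(N_\Omega)\bigr)$$
is a bijection by theorems of Steinberg and Springer \cite[III.2.4]{Ser}.
\end{say}

\begin{cor}\label{low.cor}
Let a connected reductive group act on a variety $W$ of dimension $\leq3$. After shrinking, $W$ is affine, or is $Y\times M$ or $L^\times\times M$ with a diagonal action. Here $Y$ is a flag variety of positive dimension, $L$ is a nontrivial line bundle on such a $Y$, and $M$ is affine, possibly a point.
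\end{cor}

Proof. For semisimple groups this follows from (\ref{hom.lem}) and (\ref{forms.say}). In general, $W$ is a torus torsor over its quotient $W'$ by the connected center, and we may assume that $\dim W'\leq2$. If $W'$ is affine, so is $W$. Otherwise, after shrinking, $W$ is a torus torsor over a flag variety $Y$, possibly times a curve. Split off the characters that give trivial bundles on $Y$. The remaining torus has rank $\leq1$, since $Y=\p^1$ or $\dim Y=2$. \qed

\begin{lem}\label{ss.lem}
Let $X$ be a rationally connected 4-fold, and $G\subset\bir(X)$ a maximal subgroup without an epimorphic dense orbit. Then $G$ is semisimple.
\end{lem}

Proof. $G$ is reductive by Theorem~\ref{gen.thm}. Assume that its connected center $Z$ is nontrivial, and shrink so that $X\to W$ is a $Z$-torsor. A character $\chi$ of $Z$ gives a line bundle $L_\chi$ on $W$, and $X$ is open in the sum of the $L_\chi$ over any basis of characters. As $G$ is maximal and reductive, (\ref{conv.say}) shows that $H^0(W,L_\chi)=0$ for every primitive $\chi$, also after shrinking.

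Apply (\ref{low.cor}) to $W$. If $W$ is affine, or $Y$ has Picard number 1, then $L_\chi$ or $L_{-\chi}$ has a section. So $\dim Y\geq2$.

If $M$ is a curve, then it is rational and $G$ acts trivially on it. After shrinking, $M$ splits off from $X$, so $G$ is not maximal. If $W=L^\times$, then $X$ is a $\gm^2$-torsor over $Y$, and this $\gm^2$ enlarges $G$. Thus $W=Y$. No primitive $L_\chi$ is nef, so no $L_\chi$ with $\chi\neq0$ has a section. Hence $X$ is epimorphic, a contradiction. \qed

\section{Maximality of twisted forms}

In this section $X$ is a rationally connected 4-fold, twisted in the sense of (\ref{forms.say}). Thus $B$ is a rational curve or surface, $H$ is reductive, and $C\to B$ has degree $\geq2$.

\begin{lem}\label{same.lem}
If a connected algebraic group $G'\supset G$ has the same field of invariants as $G$, then $G'=G$.
\end{lem}

Proof. Assume first that $G'$ is not semisimple. Then it has a normal subgroup $J\neq1$ that is a vector group or a central $\gm$. On a model where $G'$ acts, consider $X\to W:=X/J$. The general $G$-orbit $\Omega_1\subset W$ has smaller dimension than $\Omega$, and the quotient is again $B$.

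The map $X^H\to W^H$ is smooth, and its nonempty fibers are affine spaces or $\gm$. So distinct components of $\Omega^H$ map to distinct components of $\Omega_1^H$. Since $C\neq B$, the variety $W$ is also twisted. By (\ref{forms.say}.1), $\Omega_1=\SL_2/T$ and $\dim\Omega=3$.

We may assume that $W$ is affine. Then $X$ is birational to a $G$-line bundle over $W$. As $W^T$ is irreducible, $T$ acts by a single character on the fibers over $W^T$. The Weyl group inverts this character, so it is trivial. Any other simple factor of $G$ acts trivially on $W$, hence on the line bundle. So $\dim\Omega=2$, a contradiction.

Thus $G'$ is semisimple. Its action is twisted, since that of $G$ is. If $G\neq G'$, then (\ref{forms.say}.1) shows that $G'$ has type $A_1\times A_1$, and $G$ is a factor or a diagonal. Such a $G$ has central stabilizer on any open orbit in $\SO_4/\SO_3$ or $\p^1\times(\SO_3/\SO_2)$. Then $N_\Omega$ is connected and $C=B$, a contradiction. \qed

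\begin{prop}\label{curve.prop}
If $B=\p^1$, then $G$ is maximal iff $C$ has genus $\geq1$.
\end{prop}

Proof. If $G$ is not maximal, then by (\ref{same.lem}) some $G'\supset G$ has a dense orbit $X'$. Since $H$ is reductive, the tangent space of $(X')^H$ at any point is the image of $\operatorname{Lie}(G')^H$. So each component of $(X')^H$ is homogeneous under the connected centralizer of $H$, hence unirational. One of them dominates $C$, so $C$ is rational.

Conversely, let $C$ be rational, with Galois group $\Delta$. If $\Delta$ is cyclic, the cover is $t\mapsto t^d$. Lift a generator of $\Delta$ to an element of $N_\Omega$ of finite order $e$. By (\ref{forms.say}), $X$ is birational to $(\Omega\times\gm)/\mu_e$, on which $G\times\gm$ acts.

Otherwise $\Delta=S_3$ and $\Omega=\SO_3/(\z/2)^2$. There is only one faithful $S_3$-action on $\p^1$ up to conjugacy, so there is only one such $X$. It is the projective space of traceless symmetric $3\times3$ matrices, where $C$ is the line of diagonal matrices. So $G\subset\PGL_5$. \qed

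\begin{prop}\label{surf.prop}
If $\dim B=2$, then $G$ is maximal iff it is as in {\rm(\ref{main.thm}.8)}.
\end{prop}

Proof. Here $G=\SO_3$, $H=\SO_2$, and $X=\bigl(x_1^2+x_2^2+x_3^2=g(s,t)\bigr)$. The surface $C=X^H$ is $\bigl(u^2=g(s,t)\bigr)$, and the Weyl group acts on it by $\sigma:u\mapsto-u$.

Assume that $G$ is not maximal. By (\ref{same.lem}), some $G'\supset G$ has larger orbits. For general $x\in C$ we have $T_xX=T_x(Gx)\oplus T_xC$, and $H$ acts trivially on the second summand. So $T_x(G'x)$ contains a nonzero $H$-invariant vector, and the connected centralizer of $H$ in $G'$ acts nontrivially on $C$. Thus $C$ is ruled, and $\sigma$ normalizes a nontrivial connected linear subgroup of $\bir(C)$.

By \cite[7.2]{Ste}, $\sigma$ then normalizes a Borel subgroup of it. Being an involution, it also normalizes a 1-dimensional subgroup. The orbits of the latter form a $\sigma$-stable fibration by rational curves. So if $C$ is rational, then every fixed curve of positive genus is a double cover of $\p^1$. Geiser and Bertini involutions fix nonhyperelliptic curves of genus 3 and 4, so they are excluded. Hence the groups in (\ref{main.thm}.8) are maximal.

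Conversely, let $C$ be ruled over a curve $C'$ of positive genus. Since $B$ is rational, $\sigma$ acts nontrivially on $C'$, and $C'/\sigma=\p^1$. By Tsen's theorem, $B$ is birational to $\p^1\times(C'/\sigma)$. So we can take $g=g(t)$, and $\PGL_2$ acts on the coordinate $s$.

Finally let $C$ be rational, and $\sigma$ not of Geiser or Bertini type. By Bertini's classification \cite{BaB}, $\sigma$ is conjugate to $(v,t)\mapsto(h(t)/v,t)$. Setting $v=s+\sqrt{-1}\,u$, we can take $g=h(t)-s^2$. Then $G\subset\SO_4$. \qed

\section{Proof of Theorem~\ref{main.thm}}

\begin{say}[Proof of Theorem~\ref{main.thm}]
The groups (\ref{main.thm}.1--5) are maximal by (\ref{epi.prop}.1) and Theorem~\ref{gen.thm}. The groups (\ref{main.thm}.6) and (\ref{main.thm}.9) are maximal by (\ref{conv.say}) and (\ref{prod.lem}). For (\ref{main.thm}.7--8) use (\ref{curve.prop}) and (\ref{surf.prop}).

Conversely, let $G$ be maximal. If it has an epimorphic dense orbit, then (\ref{epi.prop}) and Theorem~\ref{gen.thm} give (\ref{main.thm}.1--5). Otherwise $G$ is semisimple by (\ref{ss.lem}).

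Assume that there is a dense orbit. It is not an $L^\times$, on which $\gm$ would enlarge $G$. So by (\ref{hom.lem}) it is $Y\times A$, where $A$ is not a point. Maximality fails whenever $A$ is an open orbit in a flag variety. This excludes
$$\SO_{n+1}/\SO_n\subset Q^n,\qquad \SO_{n+1}/\OO_n\subset\p^n,\qquad \SL_3/\GL_2\subset\p^2\times\p^2,$$
and their products. The remaining quotient of $(\SL_2/T)^2$ is the open $\SO_4$-orbit in the Grassmannian of 2-planes in $\c^4$. So $A=\SL_2/\Gamma$ and $Y=\p^1$.

If $\Gamma$ is cyclic, then $\gm\subset N_A$ enlarges $G$. The quotients of $\PGL_2$ by $(\z/2)^2$, $S_3$ and $A_4$ are open orbits in the variety of flags in $\p^2$, in $\p^3$ and in $Q^3$, respectively. This leaves (\ref{main.thm}.6).

Assume next that there is no dense orbit. If $X$ is untwisted, then no nontrivial connected group acts on $B$. So $B$ is a nonrational 3-fold, giving (\ref{main.thm}.9). If $X$ is twisted, then (\ref{curve.prop}) and (\ref{surf.prop}) give (\ref{main.thm}.7--8). Here we use that $N_\Omega$ is connected for $\Omega=\SL_2/\Gamma$ when $\Gamma$ is central, binary octahedral or binary icosahedral.

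Rationality is clear for (\ref{main.thm}.1--6) and (\ref{main.thm}.8). In (\ref{main.thm}.7), a Borel subgroup has orbits of dimension $\geq2$. So $X$ is birational to the product of a projective space and a rationally connected variety of dimension $\leq2$. \qed
\end{say}

\section{Proof of Theorem~\ref{non.thm}}

Call a $G$-variety $W$ {\it tame} if, after shrinking, it is open in an epimorphic $G'$-variety on which $G$ acts through a homomorphism $G\to G'$. By (\ref{epi.prop}) and Theorem~\ref{gen.thm}, a group that is tame on a 4-fold lies in a maximal subgroup. In both alternatives of (\ref{step.lem}), $X$ is tame.

Call a $G$-bundle {\it elementary} if it is a direct sum of bundles $L_i\otimes J_i$, where the $L_i$ are line bundles and the $J_i$ are $G$-modules. The next lemma is modeled on the twisting by invariant divisors in \cite{FFZ, Kol}.

\begin{lem}\label{triv.lem}
Let $W$ be tame but not epimorphic, and $X\to W$ an equivariant torsor under a globally generated, elementary bundle $E$. If the torsor has a section, then $X$ is tame.
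\end{lem}

Proof. Shrink so that $\o(W)\neq\c$, and let $W\subset W'$ be the epimorphic $G'$-variety. The divisorial part $D$ of $W'\setminus W$ is nonzero. Extend the $L_i$ to $W'$, and linearize them and $\o(D)$ for $G'$.

The section identifies $X$ with $\tot E$. Then $G$ acts linearly, up to translations from a finite dimensional subspace of $H^0(W,E)$. So for $n\gg0$ it acts on $X':=\tot E(nD)$, through a connected algebraic group generated by $G'$, the $\GL(J_i)$ and translations.

The bundle $E((n-1)D)$ is homogeneous and generically generated by sections, hence globally generated. So we may choose the translations to make $X'$ homogeneous. Moreover $\sym^k E(nD)^*$ embeds in a sum of copies of $\o(-kD)$, so it has no sections for $k>0$. Thus $X'$ is epimorphic. \qed

\begin{lem}\label{ext.lem}
Let $W'$ be a smooth $G$-variety, $D$ an invariant, effective divisor, and $E$ a $G$-line bundle on $W'$. Every equivariant torsor under $E$ over $W=W'\setminus D$ extends to an equivariant torsor under $E(nD)$ over $W'$, for $n\gg0$.
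\end{lem}

Proof. The torsor is an extension of $\o_W$ by $E|_W$. The inclusion $\iota:W\to W'$ is affine, so pushing forward and restricting to $\o_{W'}\subset\iota_*\o_W$ gives
$$0\to\iota_*(E|_W)\to F\to\o_{W'}\to0.$$
Choose a coherent $G$-subsheaf $F'\subset F$ that maps onto $\o_{W'}$. For $n\gg0$, the sheaf $F'+E(nD)$ is an extension of $\o_{W'}$ by $E(nD)$. \qed

\begin{say}[Proof of Theorem~\ref{non.thm}]
$G$ lies in connected algebraic groups of arbitrarily large dimension, while reductive subgroups of $\bir(X)$ have rank $\leq4$. The conclusion passes to subgroups, so we may assume that the unipotent radical $R$ of $G$ is nontrivial.

Take a series of normal subgroups of $G$ in $R$, with simple quotients $J_k$. After shrinking, it gives a tower
$$X\to\cdots\to X_1\to X_0=X/R.$$
Each $X_{k+1}\to X_k$ is a torsor under a quotient $E_k$ of $J_k\otimes\o$. Since $R$ acts trivially on $J_k$, the bundle $E_k$ is pulled back from $X_0$. We omit the steps with $E_k=0$. We assume that (\ref{non.thm}.1--3) fail, and prove that $X$ is tame, which is a contradiction.

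{\it Step 1: the base.}
The reductive group $G/R$ acts on $X_0$, and $\dim X_0\leq3$. A group of dimension $\leq1$ in a reductive $\PGL_2$-exception of (\ref{conv.say}) is tame as soon as it is reductive, since $\gm$-actions on rational 3-folds are birationally linear. So if $X_0$ is not tame, it is one of the $W$ in (\ref{non.thm}.1--2). These can be taken affine, so $X$ is a line bundle over $X_0$, contrary to our assumption. Thus $X_0$ is tame.

Suppose that $E_k$ has rank $\geq2$, so $\dim X_0\leq2$. If $X_0$ is a flag variety of dimension 2, then $X$ is tame by (\ref{step.lem}). If $X_0=\SO_3/\OO_2$, we have (\ref{non.thm}.3).

In the other cases we claim that $E_k$ is elementary. At most one simple factor $\SL_2$ acts nontrivially on $X_0$. Write $J_k=V_n\otimes J'$, where $J'$ is simple under the other factors, and $n=0$ if no simple factor acts. The fiber of $E_k$ at $x$ is $(V_n/K_x)\otimes J'$, where $K_x$ is invariant under the stabilizer of $x$ in $\SL_2$. If this stabilizer is a torus, the $V_n/K_x$ form a sum of line bundles. Otherwise it contains a conjugate of $U$, and they form the pullback of a bundle $\o(n-r)\otimes V_r$ of partial derivatives on $\p^1$. This proves the claim.

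By (\ref{step.lem}) and (\ref{triv.lem}), tameness passes from $X_k$ to $X_{k+1}$ whenever $X_k$ is epimorphic or $H^1(X_k,E_k)=0$. This settles the case when $X_0$ is affine. For the others we use (\ref{low.cor}).

{\it Step 2: $X_0=\o(a)^\times\times M$ over $\p^1$, with $a\geq1$.}
If $G$ has a second simple factor, then $M$ is a point, and there is a single step, under some $L\otimes\c^2$. The class of the torsor is invariant under the second factor, hence zero, and (\ref{triv.lem}) applies.

Otherwise the stabilizers on $X_0$ are solvable. So $X$ is an equivariant torsor under a line bundle over a 3-fold $W$, which is either $\o(a)^\times\times M$ with $M$ a curve, or an $\a^1$-torsor over $\o(a)^\times$.

Let $y$ be the fiber coordinate on $\o(a)$. In the first case, $G$ acts on $M\subset\a^1_t$ by a character, and $z=ty$ embeds $W$ in $\tot\o(a)^{\oplus2}$. In the second case, (\ref{ext.lem}) and (\ref{tors.say}) show that $W$ is the open set $(y\neq0)$ in
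$$\tot(\o(a)\oplus\o(b))\quad\mbox{or}\quad(x_0z_1-x_1z_0=y^m),\quad\mbox{where } b,m\geq1.$$
In the last variety, $(y\neq0)$ is affine. It is tame by (\ref{conv.say}), since the image of $G$ is neither solvable nor reductive. So (\ref{triv.lem}) applies.

In the remaining cases, $W$ is the complement of an invariant divisor in $\tot(\o(a)\oplus\o(b))$. By (\ref{ext.lem}), $X$ extends to a torsor under $\o(c)$ with $c\gg0$. By (\ref{tors.say}), this is a variety of type (\ref{main.thm}.1) or (\ref{main.thm}.3) on which $G$ acts. So $X$ is tame.

{\it Step 3: $X_0=Y\times M$, or $X_0=L^\times$ over a surface.}
On $Y\times M$, globally generated line bundles have $H^1=0$. Using this and (\ref{step.lem}), we see that a non-epimorphic $X_k$ of dimension $\leq3$ is one of
$$Y\times M,\qquad L^\times\mbox{ over a surface, with $L$ nef},\qquad \tot\o(a)\times M,$$
where, in the last case, $a\geq1$ and $M$ is an affine curve. We have $H^1(X_k,E_k)=0$ in the first case, and also for $L^\times$ over $\p^2$.

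For $L^\times$ over $\p^1\times\p^1$, (\ref{ext.lem}) extends $X$ to a torsor over $\tot L$, under a nontrivial nef bundle. By the computation in Step 5 of (\ref{epi.pf}), this is of type (\ref{main.thm}.1) or (\ref{main.thm}.4).

Finally let $X_k=\tot\o(a)\times M$, so $E_k=\o(c)$ with $c\geq0$. If the class of the torsor is nonzero, it is $h\cdot y^m$ with $h\in\o(M)$ and $ma=c+2$. The zeros of $h$ are the points of $M$ over which the torsor is trivial, so they form an invariant set. Removing them, we get
$$X=(x_0w_1-x_1w_0=y^m)\times M.$$

An element of $\rad G$ acts on $M$ by an automorphism of $\p^1\supset M$. It sends $y$ to $\lambda y+s$, where $\lambda\in\c^*$, and it sends $w_i$ to $\lambda^mw_i+\sum_{l<m}q_{il}y^l$. Here $s$ and the $q_{il}$ are forms in $x$ with coefficients in $\o(M)$. Indeed, one lift of this shape exists since $a\geq1$. As the class is nonzero, any other lift differs from it by a section of $E_k$, and these have degree $<m$ in $y$.

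The poles of $s$ and the $q_{il}$ along $D:=\p^1\setminus M$ are bounded. View $y$ as a coordinate on $\o(a)\boxtimes\o(nD)$, and the $w_i$ as coordinates on $\o(ma-1)\boxtimes\o(mnD)$. For $n\gg0$, $G$ acts regularly on the resulting hypersurface. It is of type (\ref{main.thm}.4) if $m\geq2$, and of type (\ref{main.thm}.1) if $m=1$. So $X$ is tame. \qed
\end{say}

\end{document}
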